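\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathcal R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ent}{\operatorname{Ent}}

\title{The entropy of orbit equivalent actions of amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which orbit equivalences between free actions of amenable groups preserve entropy, by inducing on a suitable subset.
We prove a general Abramov formula and deduce that Shannon orbit equivalence preserves entropy unless both groups are locally finite. This settles the case left open by Kerr and Li.
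We then treat cocycles of infinite entropy, where a weaker moment, determined by the isoperimetry of the group, turns out to be enough. For $\Z^d$, $d\ge2$, the exact integrability threshold is $(\log n)^{1/d}$.
\end{abstract}

\maketitle

\section{Introduction}

By the classical theorems of Dye and of Ornstein and Weiss (\cite{Dye}, \cite{OW80}), any two free ergodic probability preserving actions of countably infinite amenable groups can be placed on the same orbits.
These theorems say nothing about how far a step of one action moves a point in the coordinates of the other, and they take no notice of entropy.
One is led to ask how large these displacements can be before the entropy is lost.
This is one of the basic questions of \emph{quantitative orbit equivalence}.

To be precise, let $\alpha$ and $\beta$ be free measure preserving actions of countably infinite amenable groups $G$ and $\Lambda$ on a standard probability space $(X,\mu)$, having the same orbits. The cocycle $\kappa:G\times X\to\Lambda$ is defined by
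$$ \alpha^g x=\beta^{\kappa(g,x)}x,$$
and exchanging the actions gives a second cocycle.
We call $\kappa$ \emph{Shannon} if each $\kappa(g,\cdot)$ has finite Shannon entropy.
When the groups are finitely generated and $\omega$ is a nondecreasing function, we call $\kappa$ \emph{$\omega$-integrable} if $\int\omega(|\kappa(s,x)|)\,d\mu<\infty$ for each generator $s$, where $|\cdot|$ is the word length.
An orbit equivalence is Shannon, or $\omega$-integrable, if both cocycles are. The question is when
\begin{equation}\label{equal}
h(\alpha)=h(\beta).
\end{equation}

Austin \cite{Au} proved (\ref{equal}) for integrable orbit equivalences of finitely generated groups, together with a scaling formula for stable orbit equivalences.
Kerr and Li proved it for Shannon orbit equivalences when neither group is virtually cyclic or locally finite \cite{KL21}, and when both are finitely generated and virtually abelian \cite{KL24}.
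In the introduction of \cite{KL24} they leave open whether it holds for all groups which are not locally finite. What is missing is the case where one group is virtually cyclic and the other is not a finitely generated virtually abelian group, for instance $\Z$ and the lamplighter group. There only one inequality was known.
When both groups are locally finite, (\ref{equal}) can fail even for bounded cocycles, by work of Vershik (\cite{Ve}, see the discussion in \cite{KL24}).
For $G=\Lambda=\Z$ a $\log$-integrable cocycle is Shannon \cite{CJLT}, and Correia \cite{Co} showed that the logarithm is essentially optimal.
We know of no earlier general criterion for (\ref{equal}), among amenable groups, which allows cocycles of infinite entropy on the generators.

Our aim is to solve the problem of Kerr and Li and to go below the Shannon condition. Our approach resembles the scheme used by Galatolo, Kim and Park \cite{GKP} for return times in infinite measure.
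There the Ornstein--Weiss return time theorem does not apply to the system itself. It does apply to the first return map on a set $A$ of finite measure, whose cylinders are cylinders of the original system. Information is thus counted along the visits to $A$, and the moments of the return time govern the passage back to the true time.
In our problem the quantity which may be infinite is the entropy of the cocycle. We look for a set $A$ on which the induced orbits have a description of finite entropy, we read the names of one action from the names of the other along the visits to $A$, and we compare the frequencies of these visits. A moment condition decides whether we can find $A$.

In Section 2 we allow $\alpha$ and $\beta$ to act on different subsets $U$ and $V$, and we prove that
$$ \mu(U)\,h(\alpha)=\mu(V)\,h(\beta)$$
as soon as some set $A$ carries a graph of finite entropy with infinite components (Theorem \ref{general}).
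Graphs on the orbits are also the main tool in \cite{Au} and \cite{KL21}, where they are chosen so sparse that their entropy is negligible. This cannot be done inside the Cayley graph of $\Z$.
Here finite entropy is enough, because the graph is stored in a partition whose names cost no more than $h(\beta)$ per point.

In Section 3 we deduce (\ref{equal}) whenever $G$ is not locally finite and the single cocycle $\kappa$ is Shannon (Theorem \ref{shannon}). In fact one element of infinite order with a cocycle of finite entropy suffices.

In Section 4 we construct $A$ from an isoperimetric inequality (Theorem \ref{iso}). Among the consequences, entropy is preserved by $L^p$ orbit equivalence for every $p>0$ and all finitely generated amenable groups. For actions of $\Z^d$, $d\ge2$, it is preserved when
$$ \int \big(\log(1+|\kappa(s,x)|)\big)^{1/d}\,d\mu<\infty .$$
The last section contains an example showing that no weaker integrability condition works for $\Z^d$ (Theorem \ref{counter}).

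\section{General case}

Let $\R$ be an ergodic countable Borel equivalence relation which preserves the probability measure $\mu$ on $X$, and let $U,V\subset X$ have positive measure.
Let $\alpha$ be a free action of $G$ on $U$ whose orbits are the classes of $\R|_U$, and $\beta$ a free action of $\Lambda$ on $V$ whose orbits are the classes of $\R|_V$.
We write $gx$ and $ux$ for $\alpha^gx$ and $\beta^ux$, and we ignore null sets. Entropies are computed with the normalized measures $\mu_U$ and $\mu_V$.
The invariance of $\mu$ is used through the mass transport identity
$$\int\sum_{y\sim x}f(x,y)\,d\mu(x)=\int\sum_{x\sim y}f(x,y)\,d\mu(y),\qquad f\ge0 .$$

A finite set $D\subset\Lambda$ is $(K,\theta)$-invariant if $Kt\subset D$ for at least $(1-\theta)|D|$ elements $t\in D$.
For a countable partition $Q$ of $V$ put $Q^D(y)=(Q(uy))_{u\in D}$. If $H(Q)<\infty$, then $H(Q^D)/|D|$ converges to $h(\beta,Q)\le h(\beta)$ as $D$ becomes more and more invariant (\cite{OW87}, \cite{KLbook}).

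The \emph{label} of a pair of equivalent points $x,y\in U\cap V$ is the unique $\sigma=(g,u)\in G\times\Lambda$ with $y=gx=ux$.
A \emph{graph} on $A\subset U\cap V$ is a symmetric Borel subset $\Gamma$ of $\R|_A$ without loops. Let $m_\Gamma(\sigma)$ be the measure of the set of points from which an edge with label $\sigma$ starts, and define
$$\Ent(\Gamma)=\sum_\sigma\eta(m_\Gamma(\sigma)),\qquad \eta(m)=m\log(e/m).$$
The function $\eta$ is increasing and subadditive on $[0,1]$, and it dominates both $m$ and the entropy of the vector $(m,1-m)$. Maximizing in $m$ we also find
\begin{equation}\label{eta}
\eta(m)\le mL+e^{-L}\qquad\text{for every }L\ge0 .
\end{equation}

The first lemma is a version of a standard argument from the theory of cost (\cite{Le}, \cite{Ga}). Adding the labels one at a time gives control of the entropy.

\begin{lemma}\label{complete}
Let $\Gamma$ be a graph on $A$ with $\Ent(\Gamma)<\infty$, all of whose components are infinite. Then there is a graph $\Gamma'\supset\Gamma$ on $A$ with $\Ent(\Gamma')<\infty$ whose components are the classes of $\R|_A$.
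\end{lemma}

\begin{proof}
Since $G$ is amenable, $\R|_A$ is the union of an increasing sequence of equivalence relations $\mathcal F_n$ with finite classes \cite{OW80}.
Enumerate the labels as $\sigma_1,\sigma_2,\dots$, and let $E_k$ be the graph of all pairs of distinct points of $A$ with label $\sigma_k$ or $\sigma_k^{-1}$. Its degrees are at most $2$.

Put $\Gamma_0=\Gamma$. Suppose that $\Gamma_{k-1}\supset\Gamma$ is defined, and let $\mathcal S$ be the relation of lying in the same component of $\Gamma_{k-1}$. Fix $n$.
In each $\mathcal F_n$-class choose measurably a minimal set of $E_k$-edges of that class which, together with $\mathcal S$, connects the two ends of every $E_k$-edge of the class.
The chosen edges are fewer than the $(\mathcal S\cap\mathcal F_n)$-classes it contains. So the integral of their degree is at most
$$2\int_A\frac{d\mu(x)}{|[x]_{\mathcal S\cap\mathcal F_n}|},$$
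which tends to $0$ with $n$ because the $\mathcal S$-classes are infinite.
Add to them the edges of $E_k\setminus\mathcal F_n$, the integral of whose degree also tends to $0$, and call the resulting graph $E_k'$.
Only two labels occur in it, so for large $n$ we have $\Ent(E_k')\le2^{-k}$. Put $\Gamma_k=\Gamma_{k-1}\cup E_k'$.

The ends of every edge of $E_k$ are connected in $\Gamma_k$. Hence $\Gamma'=\bigcup_k\Gamma_k$ has the required components, and $\Ent(\Gamma')\le\Ent(\Gamma)+1$.
\end{proof}

We need the following weak form of the Rokhlin lemma of Ornstein and Weiss.

\begin{fact}[\cite{OW87}, Section II.2]\label{rokhlin}
For each $\delta>0$ there is $N$ with the following property. Given a free probability preserving action of $\Lambda$ on $(\Omega,\PP)$, a finite set $K\subset\Lambda$ and $\theta>0$, there are $(K,\theta)$-invariant finite sets $D_1,\dots,D_N$ and measurable sets $\Omega_1,\dots,\Omega_N$ such that
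$$\PP\Big(\bigcup_{i=1}^ND_i\Omega_i\Big)\ge1-\delta,\qquad \sum_{i=1}^N|D_i|\,\PP(\Omega_i)\le1+\delta .$$
\end{fact}

\begin{lemma}\label{coding}
Let $\mu(A)>0$ and let $\Gamma$ be a graph on $A$ with $\Ent(\Gamma)<\infty$ whose components are the classes of $\R|_A$. Then
$$\mu(U)h(\alpha)\le\mu(V)h(\beta).$$
\end{lemma}

\begin{proof}
We may assume $h(\beta)<\infty$. Fix a finite partition $P$ of $U$ and $\epsilon>0$. By ergodicity there is a finite $K\subset G$ with $\mu_U(KA)>1-\epsilon$.

Define a partition $Q$ of $V$ as follows. The set $V\setminus A$ is one atom. For $y\in A$, the symbol $Q(y)$ records the set of labels of the edges starting at $y$, and the symbols $P(ky)$, $k\in K$.
Since $\sum_\sigma m_\Gamma(\sigma)<\infty$, this set of labels is finite almost everywhere.
Its entropy is at most $\sum_\sigma\eta(m_\Gamma(\sigma)/\mu(V))<\infty$. Thus $Q$ is countable and $H(Q)<\infty$.

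\emph{Tiles.} Fix $\delta>0$ and take $N$ from Fact \ref{rokhlin}. As $\Lambda$ is infinite, every sufficiently invariant $D$ satisfies
\begin{equation}\label{tile}
\log(2N|D|)+H(Q^D)\le(h(\beta)+\delta)|D| .
\end{equation}
Take any free action on a space $(\Omega,\PP)$, and sets $D_i,\Omega_i$ as in Fact \ref{rokhlin} with each $D_i$ satisfying (\ref{tile}). Put $D_0=\{e\}$ and $\Omega_0=\Omega\setminus\bigcup_{i\ge1}D_i\Omega_i$.

Choose a measurable map $p:X\to V$ which sends each point into its own class and is the identity on $V$. For equivalent $x,y$ define $u(x,y)\in\Lambda$ by $p(y)=u(x,y)p(x)$.
The relation $(x,\xi)\sim(y,u(x,y)\xi)$ on $X\times\Omega$ preserves $\mu\times\PP$, and its classes project bijectively onto those of $\R$.
The two actions, the graph and the partitions lift to this extension, the lift of $\beta$ being the diagonal action. The distributions of $P$-names and $Q$-names do not change.
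We work in the extension and keep the same notation.

Let $B_i=V\times\Omega_i$. A \emph{tile} is a pair $\tau=(i,b)$ with $0\le i\le N$ and $b\in B_i$, and its points are those of $D_ib$. Every point of $V$ lies in at least one tile and in at most $\sum_i|D_i|$ tiles.
A \emph{message} is a triple $(i,t,w)$, where $t\in D_i$ and $w$ is a value of $Q^{D_i}$. We give it the probability
$$q(i,t,w)=p_i\,|D_i|^{-1}\mu_V(Q^{D_i}=w),\qquad p_0=\frac12,\quad p_i=\frac1{2N}\ \ (i\ge1).$$
The cost of the tile $\tau=(i,b)$ is $c(\tau)=-\log q(i,t,Q^{D_i}(b))$, which does not depend on $t$.
Inside $V$ the set $B_i$ is independent of $Q^{D_i}$. So (\ref{tile}) gives
\begin{equation}\label{cost}
\sum_{i=0}^N\int_{B_i}c(i,b)\,d\mu(b)\le\mu(V)h_\delta,
\end{equation}
where $h_\delta=(1+\delta)(h(\beta)+\delta)+\delta(\log2+H(Q))$.

\emph{The code.} Let $F$ run through a left F\o lner sequence of $G$, and let $x$ be distributed according to $\mu_U$. Put $W=A\cap Fx$ and consider the restriction of $\Gamma$ to $W$.
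Fix an order on $F$, and let $J\subset F$ be the set containing, for each component of this finite graph, the first $g$ such that $gx$ lies in it.
We describe $W$ and the symbols $Q(y)$, $y\in W$, by sending first $J$ and then a sequence of messages.

The components are explored one after the other, by a fixed search rule, starting from their roots $r\in Jx$. For each vertex $y$ found in the current component, the decoder knows the coordinates $g\in F$ and $u\in\Lambda$ with $y=gx=ur$.
When $y$ is examined, he checks from $u$ whether it lies in a tile already received for this component.
If it does not, we choose a tile $(i,b)$ containing $y$, say $y=tb$, and send $(i,t,Q^{D_i}(b))$. This tells him the $Q$-symbols at all the $\Lambda$-coordinates $D_it^{-1}u$.
In either case he now knows $Q(y)$, and so the labels $(g',u')$ of the edges at $y$. The corresponding neighbour has coordinates $(g'g,u'u)$, and it belongs to $W$ exactly when $g'g\in F$.

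Given $J$, the decoder always knows whether another message is due. The possible sequences of messages therefore form a prefix-free family, and their $q$-probabilities have sum at most $1$.
A tile is sent at most once for each component. By Gibbs' inequality the entropy of the whole description is at most
\begin{equation}\label{gibbs}
H(J)+\E\sum_\tau n(\tau)c(\tau),
\end{equation}
where $n(\tau)$ is the number of components of $W$ which meet $\tau$.

\emph{Counting the visits to $A$.} Let $A(\tau)$ be the set of points of $\tau$ lying in $A$. Call $y\in W$ \emph{interior} if its component in $W$ contains $A(\tau)$ for every tile $\tau$ containing $y$.
If $A(\tau)$ contains an interior point, then $n(\tau)=1$ and $A(\tau)\subset W$. Otherwise $n(\tau)\le|A(\tau)\cap W|$, and no point of this set is interior. Thus
$$\sum_\tau n(\tau)c(\tau)\le\sum_{y\in W}f(y)+\sum_{\substack{y\in W\\ \text{not interior}}}f^*(y),$$
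where
$$f(y)=\sum_{\tau\ni y}\frac{c(\tau)}{|A(\tau)|},\qquad f^*(y)=\sum_{\tau\ni y}c(\tau).$$
By mass transport and (\ref{cost}), $\int_Af\,d\mu\le\mu(V)h_\delta$ and $f^*$ is integrable. The first sum consequently has expectation at most $|F|h_\delta\,\mu(V)/\mu(U)$.

For $y\in A$ choose measurably a finite $M(y)\subset G$ such that all points of $A$ sharing a tile with $y$ are joined to $y$ by paths of $\Gamma$ inside $M(y)y$. This is possible by the assumption on the components of $\Gamma$.
A point $y=gx\in W$ is interior if $M(y)g\subset F$. So the second sum has expectation at most
$$\frac1{\mu(U)}\int_Af^*(y)\,\big|\{g\in F:M(y)g\not\subset F\}\big|\,d\mu(y),$$
which is $o(|F|)$ by dominated convergence.

The classes of $\R|_A$ are infinite, by Poincar\'e recurrence. For fixed $m$ we can then repeat the last argument with $M(y)y$ containing a connected set of $m$ vertices through $y$. It shows that the expected number of points of $W$ in components with fewer than $m$ points is $o(|F|)$.
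Hence $\E|J|\le|F|/m+o(|F|)$ for every $m$, that is, $\E|J|=o(|F|)$. By concavity, $H(J)\le|F|\,\eta(\E|J|/|F|)=o(|F|)$.

Finally, the description determines $P(gx)$ for every $g\in F$ with $gx\in KW$, and it determines which $g$ these are. They include all $g$ with $gx\in KA$ and $K^{-1}g\subset F$.
The expected number of the remaining $g\in F$ is at most $\epsilon|F|+o(|F|)$, and each of them costs at most $\log|P|$. Together with (\ref{gibbs}) this gives
$$h(\alpha,P)\le\frac{\mu(V)}{\mu(U)}h_\delta+\epsilon\log|P| .$$
We let $\delta\to0$ with $Q$ fixed, then $\epsilon\to0$, and take the supremum over $P$.
\end{proof}

\begin{theorem}\label{general}
Suppose that some set $A\subset U\cap V$ of positive measure carries a graph $\Gamma$ with $\Ent(\Gamma)<\infty$, all of whose components are infinite. Then
$$\mu(U)\,h(\alpha)=\mu(V)\,h(\beta).$$
\end{theorem}

\begin{proof}
Lemmas \ref{complete} and \ref{coding} give one inequality. The hypothesis is symmetric in $\alpha$ and $\beta$, so the other one holds as well.
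\end{proof}

When $\alpha$ is generated by a transformation $T$ of $U=X$ and $\beta$ by its first return map $T_V$, we can take the edges $(y,T_Vy)$, which have finite entropy by Kac's lemma. We then recover Abramov's formula \cite{Ab}.

\section{Shannon case}

From now on $U=V=X$ and $\kappa$ is the cocycle of the introduction. The actions need not be ergodic.
They have the same ergodic components, and the entropy of each is the integral of the entropies of its components. To prove (\ref{equal}) it is therefore enough to treat almost every component.

\begin{theorem}\label{shannon}
Let $\alpha$ and $\beta$ be free probability preserving actions of countably infinite amenable groups $G$ and $\Lambda$ with the same orbits.
Suppose that a finite set $S\subset G$ generates an infinite subgroup, and that $\kappa(s,\cdot)$ has finite Shannon entropy for every $s\in S$. Then $h(\alpha)=h(\beta)$.
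\end{theorem}

\begin{proof}
By concavity of the Shannon entropy the hypothesis holds for almost every ergodic component, so we may assume ergodicity.
Since $\kappa(s^{-1},sx)=\kappa(s,x)^{-1}$, we may also assume that $S$ is symmetric and $e\notin S$.
Let $\Gamma$ be the graph on $X$ with edges $(x,sx)$, $s\in S$. Its components are infinite because $\alpha$ is free. The label of $(x,sx)$ is $(s,\kappa(s,x))$, so
$$\Ent(\Gamma)=\sum_{s\in S}\big(1+H(\kappa(s,\cdot))\big)<\infty .$$
Theorem \ref{general} applies with $A=X$.
\end{proof}

A group is not locally finite exactly when it contains such a set $S$. Applying the theorem to whichever of the two groups is not locally finite, we obtain the answer to the question of Kerr and Li.

\begin{corollary}
Shannon orbit equivalent free probability preserving actions of two countably infinite amenable groups have the same entropy, unless both groups are locally finite.
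\end{corollary}

\section{Groups of superlinear growth}

In this section the cocycle may have infinite entropy, and $A$ has to be constructed.
Let $G$ be generated by a finite symmetric set $S$ with $e\notin S$. For finite $D\subset G$ put
$$\partial D=\{(g,s):g\in D,\ s\in S,\ sg\notin D\}.$$
We say that $\varphi:[1,\infty)\to(0,\infty)$ is an \emph{isoperimetric function} for $G$ if
\begin{enumerate}
\item $\varphi$ is continuous, nondecreasing and unbounded;
\item $\varphi(t)/t^\gamma$ is nonincreasing for some $0<\gamma<1$;
\item $|D|\le\varphi(|D|)\,|\partial D|$ for every finite nonempty $D\subset G$.
\end{enumerate}
A \emph{weight} on $\Lambda$ is a function $\ell:\Lambda\to[1,\infty)$ with $\sum_ue^{-\ell(u)}<\infty$. By (\ref{eta}), if $\ell(\kappa(s,\cdot))$ is integrable then $\kappa(s,\cdot)$ has finite entropy. We can ask for much less.

\begin{theorem}\label{iso}
Let $\alpha$ and $\beta$ be free probability preserving actions of countably infinite amenable groups $G$ and $\Lambda$ with the same orbits, where $G$ is generated by $S$ as above. Let $\varphi$ be an isoperimetric function for $G$ and $\ell$ a weight on $\Lambda$. If
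\begin{equation}\label{moment}
\int\varphi\big(\ell(\kappa(s,x))\big)\,d\mu<\infty\qquad\text{for all }s\in S,
\end{equation}
then $h(\alpha)=h(\beta)$.
\end{theorem}

The proof uses an elementary lemma on the scales at which $\varphi$ doubles. For every $k$ with $2^k\ge\varphi(1)$ choose $r_k\ge1$ with $\varphi(r_k)=2^k$.

\begin{lemma}\label{scales}
We have $r_{k+1}\ge2^{1/\gamma}r_k$, and there is a constant $C$ such that for all $w\ge1$
$$\sum_k2^k\min(w/r_k,1)\le C\varphi(w).$$
\end{lemma}

\begin{proof}
By (1) and (2), $2=\varphi(r_{k+1})/\varphi(r_k)\le(r_{k+1}/r_k)^\gamma$.
The terms with $r_k\le w$ have $2^k\le\varphi(w)$, so their sum is at most $2\varphi(w)$.
The other terms equal $w\varphi(r_k)/r_k\le\varphi(w)$, and the ratio of two consecutive ones is at most $2^{1-1/\gamma}<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iso}]
Condition (\ref{moment}) holds for almost every ergodic component, so we assume ergodicity.
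By (2) it is not affected if we replace $\ell(u)$ by $\min(\ell(u),\ell(u^{-1}))$ plus a positive constant. So we also assume that $\ell(u)=\ell(u^{-1})$ and $|S|\sum_ue^{-\ell(u)}\le1/2$.

Give the edge $(x,sx)$ the length $w(x,s)=\ell(\kappa(s,x))$. This does not depend on its orientation. Let $\rho$ be the resulting path metric on each orbit. Since $w\ge1$, the balls of a given radius have bounded cardinality.
For a label $\sigma=(g,u)$ let
$$L(\sigma)=\inf\Big\{\sum_{i=1}^n\ell(u_i):\ n\ge1,\ g=s_n\cdots s_1,\ u=u_n\cdots u_1,\ s_i\in S\Big\}.$$
Then $\sum_\sigma e^{-L(\sigma)}\le\sum_{n\ge1}2^{-n}=1$. By the cocycle identity, the label $\sigma$ of a pair of distinct points $x,y$ satisfies $L(\sigma)\le\rho(x,y)$. Thus (\ref{eta}) gives, for any graph $\Gamma$,
\begin{equation}\label{length}
\Ent(\Gamma)\le1+\int\sum_{y:(x,y)\in\Gamma}\rho(x,y)\,d\mu(x).
\end{equation}
We call the last integral the total length of $\Gamma$. By Theorem \ref{general} it is enough to find a graph of finite total length, with infinite components, on a set of positive measure.

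Put
$$\delta_k=\sum_{s\in S}\int\min\big(w(x,s)/r_k,1\big)\,d\mu .$$
By Lemma \ref{scales} and (\ref{moment}) we can fix $k_0$ with
\begin{equation}\label{sum}
\sum_{k\ge k_0}2^{k+2}\delta_k<1 .
\end{equation}
We define decreasing sets $A_k$, $k\ge k_0$, starting from $A_{k_0}=X$.
The \emph{$k$-clusters} are the components of the graph on $A_k$ which joins distinct points at distance at most $r_k$. Distances are always measured in the whole orbit.
Let $A_{k+1}$ be the union of the $k$-clusters with at least $r_{k+1}$ points. Each $(k+1)$-cluster is a union of $k$-clusters.

If for some $k$ the infinite $k$-clusters cover a set of positive measure, we are done, since the graph just described has bounded degrees and bounded edge lengths.
So suppose that all clusters are finite, and let $C_k(x)$ be the $k$-cluster of $x\in A_k$. We claim that
\begin{equation}\label{moat}
\int_{A_k}\frac{d\mu(x)}{\varphi(|C_k(x)|)}\le2\delta_k .
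\end{equation}
To see this we grow disjoint neighbourhoods around the clusters, as in the method of moats for Steiner forests \cite{GW}.
For a $k$-cluster $C$ and $0\le t\le r_k/2$ let $C^t=\{y:\rho(y,C)\le t\}$. Distinct $k$-clusters are at distance greater than $r_k$, so the sets $C^{r_k/2}$ are disjoint.
Identify the orbit with $G$. By (3), and since $m/\varphi(m)$ is nondecreasing,
$$|\partial C^t|\ge\frac{|C^t|}{\varphi(|C^t|)}\ge\frac{|C|}{\varphi(|C|)} .$$
A pair $(y,s)$ belongs to $\partial C^t$ only if $\rho(y,C)\le t<\rho(sy,C)$. This holds for a set of $t\in[0,r_k/2]$ of length at most $\min(w(y,s),r_k)$. Integrating in $t$ we get
$$\frac{r_k}2\,\frac{|C|}{\varphi(|C|)}\le\sum_{y\in C^{r_k/2}}\sum_{s\in S}\min(w(y,s),r_k).$$
Let each $y\in C^{r_k/2}$ distribute the mass $\sum_s\min(w(y,s),r_k)$ equally among the points of $C$. Mass transport gives (\ref{moat}).

If $m<r_{k+1}$ then $1\le\varphi(r_{k+1})/\varphi(m)$, and if $m\ge r_{k+1}$ then $r_{k+1}/m\le\varphi(r_{k+1})/\varphi(m)$. Since $\varphi(r_{k+1})=2^{k+1}$, inequality (\ref{moat}) yields
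\begin{equation}\label{both}
\mu(A_k\setminus A_{k+1})+r_{k+1}\int_{A_{k+1}}\frac{d\mu(x)}{|C_k(x)|}\le2^{k+2}\delta_k .
\end{equation}
By (\ref{sum}), the set $A=\bigcap_kA_k$ has positive measure.

We now build the graph. Start with all pairs of distinct points at distance at most $r_{k_0}$. These have finite total length.
For each $k\ge k_0$ and each $(k+1)$-cluster, add measurably a minimal set of edges inside the cluster, of length at most $r_{k+1}$, connecting the $k$-clusters it contains. These edges are fewer than those $k$-clusters.
By (\ref{both}) the edges added at step $k$ have total length at most $2^{k+3}\delta_k$, and by (\ref{sum}) the whole graph has finite total length.

Every cluster is connected by edges lying inside it. If $x\in A$, then for each $k$ the cluster $C_k(x)$ is contained in all the later clusters of $x$, hence in $A$, and it has at least $r_{k+1}$ points.
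The restriction of our graph to $A$ therefore has infinite components.
\end{proof}

To apply the theorem we recall two results on growth. Let $v(n)$ be the number of elements in the ball of radius $n$ of an infinite finitely generated group $G$.

\begin{fact}\label{growth}
\textup{(a) (\cite{CS})} There is $c>0$ such that $|\partial D|\ge c|D|/n$ whenever $D$ is finite and $v(n)\ge2|D|>0$.

\textup{(b) (\cite{Gr}, \cite{DW})} If $G$ does not have polynomial growth, then $v(n)/n^d\to\infty$ for every $d$.
\end{fact}

By (a), for a large constant $C$ the function $Ct^{1/d}$ is isoperimetric when $v(n)\ge c'n^d$ with $d\ge2$, and $C(2+\log t)$ is isoperimetric when $G$ has exponential growth.
Denote by
$$I_s(x)=-\log\mu\{y:\kappa(s,y)=\kappa(s,x)\}$$
the information function of the cocycle. The Shannon condition says that $I_s$ is integrable.

\begin{corollary}\label{cases}
Let $\alpha$ and $\beta$ be free probability preserving actions of countably infinite amenable groups $G$ and $\Lambda$ with the same orbits, where $G$ is finitely generated. Then $h(\alpha)=h(\beta)$ in each of the following cases.
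\begin{enumerate}
\item[(i)] $v(n)\ge cn^d$ with $c>0$, $d\ge2$, and $\int I_s^{1/d}\,d\mu<\infty$ for all $s\in S$.
\item[(ii)] $v(n)\ge cn^d$ with $c>0$, $d\ge2$, the group $\Lambda$ is finitely generated of polynomial growth, and $\kappa$ is $(\log(1+n))^{1/d}$-integrable.
\item[(iii)] $G$ has exponential growth, $\Lambda$ is finitely generated, and $\kappa$ is $\log(1+n)$-integrable.
\item[(iv)] $\Lambda$ is finitely generated and both cocycles are $n^p$-integrable for some $p>0$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i) let $\nu$ be the average of the distributions of the $\kappa(s,\cdot)$, $s\in S$. Put $\ell=1-\log\nu$ on the support of $\nu$ and extend it to a weight. Then $\ell(\kappa(s,x))\le1+\log|S|+I_s(x)$.
For (ii) use the weight $C\log(2+|u|)$, and for (iii) the weight $C(1+|u|)$, with $C$ large. In these three cases (\ref{moment}) holds.

In (iv), suppose first that one of the groups, say $G$, does not have polynomial growth. Choose $d\ge\max(2,1/p)$. By Fact \ref{growth}, Theorem \ref{iso} applies with $\varphi(t)=Ct^{1/d}$ and $\ell(u)=C(1+|u|)$.
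If both groups have polynomial growth, the weight $C\log(2+|u|)$ is integrable along $\kappa(s,\cdot)$. Then $\kappa(s,\cdot)$ has finite entropy by (\ref{eta}), and Theorem \ref{shannon} applies.
\end{proof}

\section{A counterexample}

We show that Corollary \ref{cases}(ii) cannot be improved for $\Z^d$. The example is obtained by sorting the blocks of a Bernoulli field along a sparse sequence of scales.
The idea of sorting goes back to Vershik's lacunary isomorphism theorem \cite{Ve}, and examples for $\Z$ which permute the blocks of an odometer are in \cite{Co}.

\begin{theorem}\label{counter}
Let $d\ge2$ and let $\omega:[0,\infty)\to[0,\infty)$ be nondecreasing. All $\omega$-integrable orbit equivalences between free probability preserving actions of $\Z^d$ preserve entropy if and only if
$$\liminf_{n\to\infty}\frac{\omega(n)}{(\log n)^{1/d}}>0 .$$
If the lower limit is zero, some free ergodic action of entropy $\log2$ is $\omega$-integrably orbit equivalent to an action of entropy $0$.
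\end{theorem}

\begin{proof}
If the lower limit is positive we apply Corollary \ref{cases}(ii). Suppose that it is zero.

Put $b_0=1$. We choose inductively a multiple $a_k\ge2b_{k-1}$ of $b_{k-1}$ so that
\begin{equation}\label{choice}
b_k=a_k4^{a_k^d}\qquad\text{satisfies}\qquad \omega(b_k^2)\le2^{-k}a_k .
\end{equation}
This is possible. Indeed, let $a$ be the largest multiple of $b_{k-1}$ with $(a4^{a^d})^2\le n$. As $n\to\infty$ it is asymptotic to $(\log n/\log16)^{1/d}$, and we can take $n$ large with $\omega(n)/(\log n)^{1/d}$ as small as we wish.

Let $\alpha$ be the product of the uniform Bernoulli shift on $\{0,1\}^{\Z^d}$ with the odometer $\varprojlim\Z^d/b_k\Z^d$. It is free and ergodic, and $h(\alpha)=\log2$.
Each orbit is a copy of $\Z^d$ coloured by $0$ and $1$. The odometer divides it into nested grids of cubes of sides $b_0,a_1,b_1,a_2,\dots$. By the \emph{name} of a cube we mean its colouring in the original coordinates.

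We give new coordinates to each cube of side $m$, that is, a bijection $\pi$ onto $\{0,\dots,m-1\}^d$. For $m=b_0$ there is no choice.
In an $a_k$-cube the $b_{k-1}$-cubes stay in their places, each with its new coordinates.
In a $b_k$-cube we sort the $a_k$-cubes according to a fixed order on the names, breaking ties by their original positions. We put them in this order into the available places, taken lexicographically, again each with its new coordinates.

The map $\pi$ depends only on the name of the cube. On a subcube it differs from the map of that subcube by a constant vector. So the difference $\pi(y)-\pi(x)$ is the same in all cubes containing $x$ and $y$.
Both the old and the new coordinates of $x$ in its cube of side $m$ are uniformly distributed. By the Borel--Cantelli lemma, the distance from $x$ to the boundary of its $b_k$-cube tends to infinity almost surely, in both systems of coordinates.
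Hence $y\mapsto\pi(y)-\pi(x)$ is a bijection from the orbit of $x$ onto $\Z^d$. Define $\beta^zx$ to be the point sent to $z$. Then $\beta$ is a free action with the same orbits as $\alpha$, and so it preserves the measure and is ergodic.

We estimate the cocycles. Fix $z\in\Z^d$ and let $k$ be the largest index such that $x$ and $\alpha^zx$ lie in different $a_k$-cubes, with $k=0$ if there is none.
A given value $k\ge1$ has probability at most $d\|z\|_\infty/a_k$.
The two points lie in the same $a_{k+1}$-cube, inside which each point is moved only within its own $b_k$-cube. Thus
$$\|\kappa(z,x)-z\|_\infty\le2b_k .$$
For large $k$ this gives $|\kappa(z,x)|\le b_k^2$, so $\int\omega(|\kappa(z,x)|)\,d\mu<\infty$ by (\ref{choice}).
The cubes are also cubes in the new coordinates, and the same argument applies to the other cocycle.

It remains to show that $h(\beta)=0$. Let $P_j(x)$ record the original position of $x$ in its $b_j$-cube and the colours of the points $\alpha^zx$, $\|z\|_\infty\le j$. These finite partitions increase and generate the $\sigma$-algebra.
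Let $k>j$. A $b_k$-cube contains $N_k=4^{da_k^d}$ cubes of side $a_k$, which have $2^{a_k^d}$ possible names.
Since they have been sorted, the number of occurrences of each name determines which name occupies each place.
This determines $P_j$ at each new position, except for the points whose window of radius $j$ leaves their $a_k$-cube. The new positions of these points are determined too, and their proportion is at most $2dj/a_k$.
The $P_j$-name of a $b_k$-cube in the new coordinates therefore takes at most $\exp(\theta_kb_k^d)$ values, where
$$\theta_k=\frac{2^{a_k^d}\log(N_k+1)}{N_ka_k^d}+\frac{2dj}{a_k}\log|P_j|\longrightarrow0 .$$
The $\beta$-name of $x$ on $\{0,\dots,n-1\}^d$ is determined by the new position of $x$ in its $b_k$-cube and by at most $(n/b_k+2)^d$ such names.
Hence $h(\beta,P_j)\le\theta_k$ for every $k>j$. So $h(\beta,P_j)=0$ for all $j$, and $h(\beta)=0$.
\end{proof}

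\begin{remark}
The exponent $1/d$ has the same origin in both halves of Theorem \ref{counter}. Changing the entropy requires moving a cube of side $a$ with a freedom of order $a^d$ units of information, while only a proportion $1/a$ of the edges cross its boundary.
We have proved optimality only for $\Z^d$. We do not know whether (\ref{moment}), with the best isoperimetric function, is optimal for groups of superpolynomial growth.
\end{remark}

\end{document}
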